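\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bK}{\mathbf K}
\newcommand{\bQ}{\mathbf Q}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}
\title{Uniform boundedness for rational functions\\ with a periodic critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the Lang--Vojta conjecture on the non-density of integral points implies the Uniform Boundedness Conjecture of Morton and Silverman for all non-polynomial rational functions with a critical cycle of a given length. This holds in every degree, and uniformly over number fields of bounded degree. For quadratic functions we prove two unconditional results. The conjecture of Canci and Vishkautsan on critical $2$-cycles is true, and Vishkautsan's conjecture on critical $3$-cycles has at most finitely many counterexamples of each period. Under the Lang--Vojta conjecture, it follows that Vishkautsan's list of six preperiodicity graphs accounts for all but finitely many conjugacy classes.
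\end{abstract}

\section{Introduction}

The subject of this article is the set of rational preperiodic points of a rational function that has a periodic critical point. The existing classifications of such sets each begin by assuming a bound on the periods, in the form of a conjecture made for the family at hand. Our aim is to derive such bounds, in all degrees at once, from one standard conjecture of Diophantine geometry.

Let $\phi:\PP^1\to\PP^1$ be a rational function of degree $d\ge2$ over a number field $K$. A point is \emph{preperiodic} if its forward orbit is finite, and $\PrePer(\phi,K)$ denotes the set of such points in $\PP^1(K)$. This finite set, with the arrows $P\to\phi(P)$, is the \emph{preperiodicity graph} of $\phi$. A \emph{critical $n$-cycle} is a periodic orbit of length $n$ containing a critical point. The central problem is the following conjecture \cite{MS}, which we state for $\PP^1$.

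\begin{conj}[Uniform Boundedness Conjecture]
The cardinality of $\PrePer(\phi,K)$ is bounded in terms of $d$ and $[K:\Q]$ alone.
\end{conj}

Bounds that also depend on the number of primes of bad reduction are known \cite{MS,Ben,CP}. Over a fixed number field, Looper obtained uniform bounds for polynomials from the $abcd$ conjecture \cite{Loo1}, and for polynomials with a finite critical $n$-cycle from the $abc$ conjecture \cite{Loo2}. Ji and Xie \cite{JX} proved the function field analogue along every one-parameter family. We know of no earlier bound over number fields, even under a standard conjecture, for general rational functions with a critical $n$-cycle.

For $d=2$ and $K=\Q$ there are precise predictions. Poonen \cite{Poo} treated $n=1$, Canci and Vishkautsan \cite{CV} treated $n=2$, Vishkautsan \cite{Vis} treated $n=3$, and Dunaisky and Krumm \cite{DK} treated $n=4$. The classifications for $n=2$ and $n=3$ rest on the following statements.

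\begin{conjecture}[\cite{CV}]\label{c:two}
A quadratic rational function over $\Q$ with a rational critical $2$-cycle has no rational cycle of length greater than $2$.
\end{conjecture}

\begin{conjecture}[\cite{Vis}]\label{c:three}
A quadratic rational function over $\Q$ with a rational critical $3$-cycle has no other rational cycle of length greater than $2$.
\end{conjecture}

Cycles of length $3$ to $6$ are excluded in \cite{CV} for the first conjecture, and cycles of length $3$ and $4$ are excluded in \cite{Vis} for the second.

Our hypothesis is the conjecture of Lang and Vojta (see \cite{Abr}). It is purely qualitative, with no height inequality, and we need it only over $\Q$.

\begin{conj}[Lang--Vojta]
Let $X$ be a smooth projective variety of positive dimension over $\Q$, and let $E$ be a reduced normal crossings divisor such that $K_X+E$ is big. For every model $\mathcal U$ of $X\setminus E$ over a ring $\Z[1/N]$, the set $\mathcal U(\Z[1/N])$ is not Zariski dense in $X$.
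\end{conj}

Call a cycle $O$ \emph{exceptional} if $\phi^{-1}(O)=O$. Our main result says that the primes of bad reduction can be replaced by the primes at which one chosen cycle is repelling.

\begin{theorem}\label{t:main}
Assume the Lang--Vojta conjecture. Given $d\ge2$, $n,D\ge1$ and $s\ge0$, there is a constant $B=B(d,n,D,s)$ with the following property. Let $[K:\Q]\le D$ and let $\phi\in K(z)$ have degree $d$. Suppose that $\phi$ has a non-exceptional cycle of length $n$ in $\PP^1(\overline K)$ whose multiplier is integral outside a set of at most $s$ rational primes. Then $\#\PrePer(\phi,K)\le B$.
\end{theorem}

A critical cycle has multiplier $0$, so that $s=0$ however many bad primes there are.

\begin{cor}\label{c:crit}
Assume the Lang--Vojta conjecture and fix $n\ge1$. The Uniform Boundedness Conjecture holds, in every degree, for each of the following classes:
\begin{enumerate}[(i)]
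\item rational functions with a critical $n$-cycle that are not conjugate to polynomials;
\item polynomials with a finite critical $n$-cycle;
\item rational functions with an $n$-cycle of a prescribed multiplier $\lambda\ne0$.
\end{enumerate}
\end{cor}

Theorem \ref{t:main} also covers the Newton maps of all squarefree polynomials of degree at least $3$. It covers Latt\`es maps as well, and so extends Abramovich's derivation \cite{Abr} of uniform boundedness of torsion on elliptic curves from the same conjecture. It does not settle the family $z^2+c$, whose only persistent critical cycle is exceptional. The constant $B$ is ineffective, and we do not remove its dependence on $n$.

The next two results are unconditional.

\begin{theorem}\label{t:two}
A quadratic rational function over $\R$ with a real critical $2$-cycle has no cycle of length greater than $2$ in $\PP^1(\R)$. In particular, Conjecture \ref{c:two} is true.
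\end{theorem}

Thus the classification in \cite[Theorem 1]{CV}, with thirteen graphs and at most nine preperiodic points, needs no assumption.

\begin{theorem}\label{t:three}
Let $m\ge5$. Every component of the curve parametrizing quadratic rational functions with a critical $3$-cycle and a marked point of period $m$ has genus at least $2$. Hence, over any number field, only finitely many conjugacy classes with a rational critical $3$-cycle have a rational point of period $m$.
\end{theorem}

For all sufficiently large $m$ this also follows from \cite{JX}. The application below needs every $m\ge5$.

\begin{cor}\label{c:six}
Assume the Lang--Vojta conjecture. Apart from finitely many conjugacy classes, every quadratic rational function over $\Q$ with a rational critical $3$-cycle satisfies Conjecture \ref{c:three}, has one of the six graphs of \cite[Table 1]{Vis}, and has at most eleven rational preperiodic points.
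\end{cor}

To prove Theorem \ref{t:main} we mark a few preimages of the given cycle. At a prime where the cycle is not repelling, a point very near a marked point has its orbit trapped, and this almost never happens to a preperiodic point. So preperiodic points are integral with respect to the marked points, up to denominators dividing a fixed power of a discriminant (Section \ref{s:suff}). In Section \ref{s:forms} we show that unboundedly many such points would give a dense set of integral points on a variety of log general type. This step follows the fibered power strategy of Caporaso, Harris and Mazur \cite{CHM}. That strategy was applied to stably integral points by Abramovich \cite{Abr}, by Pacelli \cite{Pac} for fields of bounded degree, and by Ascher, DeVleming and Turchet \cite{ADT}. Our points need not be stably integral, and we construct the required differential forms directly. Section \ref{s:quad} treats quadratic functions.

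\section{Preliminaries}

\subsection{Multipliers and exceptional cycles}\label{s:exc}
The \emph{multiplier} of an $n$-cycle through $\alpha$ is $\lambda=(\phi^n)'(\alpha)$. The cycle is exceptional exactly when $\phi$ is totally ramified at each of its points, that is, when $\phi^{-n}(\alpha)=\{\alpha\}$. In that case $\lambda=0$, and up to conjugacy either $\phi$ is a polynomial and the cycle is $\{\infty\}$, or $\phi=z^{-d}$ and the cycle is $\{0,\infty\}$ (see \cite[Chapter 1]{Sil}). A polynomial with a finite exceptional point is conjugate to $z^d$.

The maps $z^{\pm d}$ have the non-exceptional fixed point $1$, of multiplier $\pm d$. Corollary \ref{c:crit} therefore follows from Theorem \ref{t:main}.

\subsection{Ultraproducts of number fields}\label{s:ultra}
We use ultraproducts to pass to the generic point of a sequence. Let $K_\nu$, $\nu\ge1$, be Galois extensions of $\Q$ whose groups are identified with one finite group $G$. Fix a nonprincipal ultrafilter on the indices; ``almost all $\nu$'' refers to it. Let $\bK$ be the ultraproduct of the $K_\nu$. The group $G$ acts on $\bK$, and its fixed field $\bQ$ is the ultrapower of $\Q$.

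If $X_\nu\subset K_\nu$ are finite sets with $\#X_\nu\to\infty$, their ultraproduct is uncountable. Indeed, given elements $x^{(1)},x^{(2)},\dots$, one can choose $x_\nu\in X_\nu$ different from $x^{(j)}_\nu$ for all $j<\#X_\nu$.

For a finite set $T\subset\bK$ and a finite place $v$ of $K_\nu$, put
\[
\|T\|_v=\max\bigl(\{1\}\cup\{|t_\nu|_v:t\in T\}\bigr).
\]
We say that a finite set $Y\subset\bK$ is \emph{dominated by} $T$ if there is an integer $C\ge1$ such that, for almost all $\nu$,
\[
\|Y\|_v\le\|T\|_v^C\qquad\text{for every finite place $v$ of }K_\nu .
\]
This does not depend on the choice of representatives. Finite unions of dominated sets are dominated. If $T$ is $G$-stable, so are their conjugates.

\subsection{Pluricanonical forms}\label{s:val}
Let $L$ be a finitely generated field of transcendence degree $N\ge1$ over $\Q$. A \emph{form of weight $\ell$} is an element of $(\bigwedge^N\Omega^1_{L/\Q})^{\otimes\ell}$. By a \emph{valuation} of $L$ we always mean the order of vanishing along a prime divisor on some smooth model. For a valuation $w$ and a form $\Omega$ of weight $\ell$, put
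\[
A_w(\Omega)=\ord_w(\Omega)+\ell .
\]
Thus $\Omega$ has at most a logarithmic pole at $w$ when $A_w(\Omega)\ge0$, and is regular at $w$ when $A_w(\Omega)\ge\ell$. We use two standard facts.
\begin{enumerate}[(F1)]
\item The form $\dlog z_1\wedge\dots\wedge\dlog z_N$ has $A_w\ge0$. It has $A_w\ge1$ if all the $z_i$ are units at $w$.
\item Let $L/F$ be finite, and let $w'$ lie over $w$ with ramification index $e$. Then $A_{w'}(\Omega)=eA_w(\Omega)$ for every form $\Omega$ of $F$. This is the ramification formula.
\end{enumerate}

\section{Sufficiency of a uniform Siegel theorem}\label{s:suff}

The Diophantine input is the following statement, proved in Section \ref{s:forms}.

\begin{prop}\label{p:siegel}
Assume the Lang--Vojta conjecture. Let $S\subset\bK$ be a finite set containing $0$ and $1$, and let $T$ be a finite subset of the field $\Q(S)$. There are only countably many $x\in\bK\setminus S$ such that $\{(x-a)^{\pm1}:a\in S\}$ is dominated by $T$.
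\end{prop}

In this section we deduce Theorem \ref{t:main} from it.

\subsection{Orbits near the preimages of a fixed point}
Let $k$ be a field with a non-archimedean absolute value. The chordal distance on $\PP^1(k)$ is the ultrametric
\[
\dist(z,z')=\frac{|z-z'|}{\max(1,|z|)\max(1,|z'|)},\qquad \dist(z,\infty)=\frac1{\max(1,|z|)} .
\]
Let $\phi\in k(z)$ have a fixed point $\alpha\in k$ of multiplier $\lambda$. Let $\Sigma\subset\PP^1(k)$ be a finite set with $\alpha\notin\Sigma$ and $\phi^4(\Sigma)=\{\alpha\}$. Write
\begin{equation}\label{e:local}
\phi(\alpha+u)=\alpha+\gamma u^e\,\frac{P(u)}{Q(u)},\qquad \gamma\ne0,\quad e\ge1,\quad P(0)=Q(0)=1,
\end{equation}
with polynomials $P,Q$. Let $\tau\ge1$ be a real number such that
\begin{enumerate}[(a)]
\item $\dist(\phi(z),\phi(z'))\le\tau\dist(z,z')$ for all $z,z'$;
\item $|\alpha|\le\tau$, and $\dist(\alpha,a)\ge\tau^{-1}$ for all $a\in\Sigma$;
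\item $\gamma$ and the coefficients of $P$ and $Q$ have absolute value at most $\tau$.
\end{enumerate}
Fix an integer $C\ge8$. Call $z$ \emph{close} if $\dist(z,a)<\tau^{-C}$ for some $a\in\Sigma$.

\begin{lemma}\label{l:trap}
Let $O$ be the forward orbit of a preperiodic point in $\PP^1(k)$.
\begin{enumerate}[(i)]
\item The number of close points in $O$ is at most $4+4\,\#O/(C-2)$.
\item If $|\lambda|\le1$, every close point of $O$ is among its last four non-periodic points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\{z\in k:|z-\alpha|<\tau^{-1}\}$. By (b), no point of $\Delta$ is close. Also by (b), if $\dist(z,\alpha)<\tau^{-3}$ then $\max(1,|z|)=\max(1,|\alpha|)\le\tau$, and so $z\in\Delta$. If $z$ is close, (a) gives $\dist(\phi^j(z),\alpha)<\tau^{j-C}$ for $j\ge4$. Therefore
\begin{equation}\label{e:enter}
z\text{ close}\quad\Longrightarrow\quad\phi^j(z)\in\Delta\ \text{ for }4\le j\le C-3 .
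\end{equation}
So at most four of any $C-2$ consecutive points of $O$ are close. This proves (i).

For $|u|<\tau^{-1}$ we have $|P(u)|=|Q(u)|=1$. Suppose $|\lambda|<1$, which includes the case $e\ge2$. Then \eqref{e:local} gives $0<|\phi(z)-\alpha|<|z-\alpha|$ on $\Delta\setminus\{\alpha\}$, so $\alpha$ is the only preperiodic point in $\Delta$.

Suppose $|\lambda|=1$, so that $e=1$ and $\gamma=\lambda$. If $p_i,q_j$ are the coefficients of $P,Q$, then
\[
uP(u)Q(u')-u'P(u')Q(u)=\sum_{i,j}p_iq_j\,(u^{i+1}u'^{\,j}-u'^{\,i+1}u^j).
\]
Let $u\ne u'$ have absolute value less than $\tau^{-1}$. Since $|p_iq_j|\le\tau^{i+j}$, every term with $i+j\ge1$ is smaller than the first term $u-u'$. Hence $\phi$ is an isometry on $\Delta$.

In both cases $\phi(\Delta)\subset\Delta$, and every preperiodic point in $\Delta$ is periodic. Let $z\in O$ be close. By \eqref{e:enter}, $\phi^4(z)$ is periodic and its cycle lies in $\Delta$. Since $z\notin\Delta$, the point $z$ is not periodic. This proves (ii).
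\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Suppose there are $K_\nu,\phi_\nu$ satisfying the hypotheses with $\#\PrePer(\phi_\nu,K_\nu)\to\infty$. We drop the index $\nu$ where possible. Replacing $\phi$ by $\phi^n$, and $d$ by $d^n$, we may assume that the given cycle is a fixed point $\alpha$ with $\phi^{-1}(\alpha)\ne\{\alpha\}$.

Choose $\beta_0\ne\alpha$, $\beta_1$ and $\beta_2$ with $\beta_2\mapsto\beta_1\mapsto\beta_0\mapsto\alpha$. These four points are distinct. Put
\[
\Sigma=\{\beta_0,\beta_2\}\cup\phi^{-1}(\beta_0)\cup\phi^{-1}(\beta_2).
\]
Then $\beta_1\in\Sigma$, $\alpha\notin\Sigma$ and $\phi^4(\Sigma)=\{\alpha\}$. The points of $\Sigma$ have bounded degree, so we may enlarge $K_\nu$ to a Galois extension of $\Q$, of bounded degree, over which they are rational. Conjugate so that $(\beta_0,\beta_1,\beta_2)=(0,1,\infty)$, and let $S=\Sigma\setminus\{\infty\}$. All zeros and poles of $\phi$ lie in $S$, and $\phi(\infty)=1$. Hence
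\begin{equation}\label{e:prod}
\phi(z)=\prod_{a\in S}(z-a)^{e_a},\qquad \alpha=\phi(0).
\end{equation}
Number the elements of $S$, starting with $0$ and $1$. Pass to a subsequence on which the Galois group $G$, the size of $S$, the exponents $e_a$ and the local degree at $\alpha$ are constant. We now regard $S$ as a subset of $\bK$. By \eqref{e:prod}, both $\phi$ and $\alpha$ are defined over $\Q(S)$.

Write $\phi$ as a quotient of two monic polynomials of degree $d$, with resultant $\mathcal R\ne0$. Let $T\subset\Q(S)$ consist of the following elements:
\begin{itemize}
\item $b^{4d}/\mathcal R^2$, for every coefficient $b$ of these two polynomials;
\item $\alpha$, and $a$, $\frac1{\alpha-a}$, $\frac\alpha{\alpha-a}$, $\frac a{\alpha-a}$, $\frac{\alpha a}{\alpha-a}$ for $a\in S$;
\item $\gamma$ and the coefficients of $P$ and $Q$ in \eqref{e:local}.
\end{itemize}
For almost all $\nu$, conditions (a)--(c) hold at every finite place $v$ of $K_\nu$ with $\tau=\|T\|_v$. Conditions (b) and (c) are immediate. For (a), recall that $\phi$ is Lipschitz with constant $|\mathrm{Res}(\phi)|_v^{-2}$, where the resultant is computed after scaling the largest coefficient to a unit \cite[Theorem 2.14]{Sil}.

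At most $s'=s\,\#G$ finite places of $K_\nu$ have $|\lambda|_v>1$. Take $C=8s'+8$. The equation $\phi^i(z)=\phi^j(z)$, $i<j$, has at most $d^i+d^j$ solutions. So there are finite forward orbits $O_\nu\subset\PP^1(K_\nu)$ with $\#O_\nu\to\infty$. Let $X_\nu$ be the set of points of $O_\nu$ that are not close at any finite place. The four points in Lemma \ref{l:trap}(ii) do not depend on the place, so
\[
\#X_\nu\ \ge\ \#O_\nu-4-s'\Bigl(4+\frac{4\,\#O_\nu}{C-2}\Bigr)\ \ge\ \tfrac12\,\#O_\nu-4s'-4 .
\]
Let $x\in X_\nu$. Then $x\notin\Sigma$, and at every finite place $|x|_v\le\|T\|_v^C$ and $|x-a|_v\ge\|T\|_v^{-C}$ for $a\in S$. Since $S\subset T$, also $|x-a|_v\le\|T\|_v^C$. Thus every element of the ultraproduct of the $X_\nu$ satisfies the condition of Proposition \ref{p:siegel}. This ultraproduct is uncountable, a contradiction. \qed

\section{Constructing varieties of log general type from the points}\label{s:forms}

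\subsection{A form of the Lang--Vojta conjecture}
Let $T,Y$ be finite subsets of a finitely generated field. Call a valuation $w$ \emph{admissible} for $(T,Y)$ if either $w(t)<0$ for some $t\in T$, or $w(y)\ge0$ for all $y\in Y$.

\begin{lemma}\label{l:LV}
Assume the Lang--Vojta conjecture. Let $F\subset\bQ$ be finitely generated and transcendental over $\Q$, and let $T,Y\subset F$ be finite sets with $Y$ dominated by $T$. Let $\Omega_1,\dots,\Omega_p$ be nonzero forms of $F$ of weight $\ell$. Suppose they have $A_w\ge0$ for all $w$, and $A_w\ge\ell$ for all admissible $w$. Then $F$ is not algebraic over the field generated by the ratios $\Omega_i/\Omega_j$.
\end{lemma}

\begin{proof}
Let $C$ be the exponent of domination. Choose a smooth projective model $X$ of $F$ on which the maps
\[
[1:(t^C)_{t\in T}]\qquad\text{and}\qquad[1:(t^C)_{t\in T}:(y)_{y\in Y}]
\]
to projective space are morphisms. It is geometrically irreducible, since $\Q$ is algebraically closed in $\bQ$. Let $D_1,D_2$ be the pullbacks of the first coordinate hyperplanes. Their multiplicities along a prime divisor $w$ are
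\[
\max_{t}\bigl(0,-Cw(t)\bigr)\qquad\text{and}\qquad\max_{t,y}\bigl(0,-Cw(t),-w(y)\bigr).
\]
So $D_2-D_1$ is effective, and every prime divisor outside its support $E$ is admissible. After blowing up, we may assume that $E$ has normal crossings. The $\Omega_i$ are then sections of $\ell(K_X+E)$. If $F$ were algebraic over their ratios, $K_X+E$ would be big.

The inclusion $F\subset\bQ$ is represented by points $P_\nu\in X(\Q)$. A nonzero rational function is defined and nonzero at $P_\nu$ for almost all $\nu$. Hence any set containing almost all the $P_\nu$ is Zariski dense.

Extend $X$ and the two morphisms to a projective model over some $\Z[1/N]$ on which $D_2-D_1$ remains effective. For almost all $\nu$ and all primes $q\nmid N$, the intersection multiplicities of $P_\nu$ with $D_1$ and $D_2$ at $q$ are
\[
\log_q\|T\|_q^C\qquad\text{and}\qquad\log_q\max\bigl(\|T\|_q^C,\|Y\|_q\bigr).
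\]
These are equal, by domination. So almost all $P_\nu$ are $\Z[1/N]$-points of the complement of $D_2-D_1$. By the Lang--Vojta conjecture, $K_X+E$ is not big.
\end{proof}

\subsection{Proof of Proposition \ref{p:siegel}}
Suppose there are uncountably many such $x$. We construct forms that contradict Lemma \ref{l:LV}. Put $g=\#G$.

\subsubsection{The fields}
Let $L_0$ be the field generated by the $G$-conjugates of $S$, and let $Z_0$ be a transcendence basis of $L_0$ over $\Q$, possibly empty. Enlarging $T$ inside $L_0$ preserves domination. We may therefore assume that
\begin{itemize}
\item $T$ is $G$-stable and contains $S$, $Z_0$ and the inverses of the elements of $Z_0$;
\item for each $\sigma\in G$ acting nontrivially on $L_0$, there is $b\in T$ with $\sigma b\ne b$ and $1/(\sigma b-b)\in T$.
\end{itemize}
Write each $t\in T$ as $P_t/P$, where $P_t$ and the common denominator $P\ne0$ are polynomials over $\Q$ in the elements $\sigma a$, for $\sigma\in G$ and $a\in S$. Replacing $P$ by the product of its conjugates, we make it $G$-invariant. Let $\delta\ge1$ bound the degrees of all these polynomials. Put
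\[
k=2g+3,\qquad \ell=gk,\qquad R=g\ell\delta+1,\qquad r=R\cdot\#S .
\]

Uncountably many of the $x$ have the same stabilizer in $G$. The algebraic closure in $\bK$ of a finitely generated field is countable. So among these $x$ we can choose $x_1,\dots,x_r$ such that $x_i$ is transcendental over $L_{i-1}$, where $L_i=L_{i-1}(\sigma x_i:\sigma\in G)$. Put $L=L_r$ and $F=L^G\subset\bQ$. The extension $L/F$ is Galois of degree at most $g$.

Let $Y$ consist of all conjugates of $b^{\pm1}$ for $b\in Z_0$, and of $(x_i-a)^{\pm1}$ for $1\le i\le r$ and $a\in S$. Then $Y$ is dominated by $T$. Let $T',Y'\subset F$ be the sets of coefficients of $\prod_{t\in T}(U-t)$ and $\prod_{y\in Y}(U-y)$. By Gauss's lemma, for any non-archimedean absolute value,
\[
\max_{t'\in T'}|t'|=\prod_{t\in T}\max(1,|t|),
\]
and likewise for $Y$. Hence $Y'$ is dominated by $T'$. Moreover, a valuation of $F$ is admissible for $(T',Y')$ exactly when its extensions to $L$ are admissible for $(T,Y)$.

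\subsubsection{The forms}
For each $i$ choose a transcendence basis $Z_i$ of $L_i/L_{i-1}$ that consists of conjugates of $x_i$ and contains $x_i$. Then
\[
\omega=\bigwedge_{z\in Z_0\cup\dots\cup Z_r}\dlog z
\]
is a nonzero form of $L$ of weight $1$. Call a form of weight $j$ \emph{good} if it is a $\Q$-linear combination of products of $j$ forms of the shape $\dlog z_1\wedge\dots\wedge\dlog z_N$, with all $z_i\in Y$. Conjugates and products of good forms are good. By (F1), a good form has $A_w\ge0$ for every $w$.

Let $\Lambda_i$ be the $\Q$-span of the functions $x_i/(x_i-a)$, $a\in S$. It contains $1$ and $y_i:=x_i/(x_i-1)$. The differential $da$ is a linear combination of the $db$ with $b\in Z_0$. So replacing $\dlog x_i$ by $\dlog(x_i-a)$ multiplies $\omega$ by $x_i/(x_i-a)$, and this can be done for all $i$ at once. Writing $\Lambda_i^j$ for the span of the $j$-fold products of elements of $\Lambda_i$, we conclude that
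\begin{equation}\label{e:good}
h_1\cdots h_r\,\omega^k\ \text{ is good whenever }h_i\in\Lambda_i^k\text{ for all }i .
\end{equation}

Choose $a_1,\dots,a_r\in S$ so that each element of $S$ occurs $R$ times, and put
\[
\theta_i=\frac{x_i}{(x_i-1)(x_i-a_i)} .
\]
The construction rests on the two identities
\begin{equation}\label{e:key}
\theta_i=(y_i-1)\,\frac{x_i}{x_i-a_i},\qquad a_i\theta_i=\Bigl(\frac{x_i}{x_i-a_i}-1\Bigr)y_i .
\end{equation}
They show that $\theta_i$ and $a_i\theta_i$ both lie in $\Lambda_i^2$. Thus each new point $x_i$ absorbs one factor from the base, at no cost in weight. Define
\[
\Omega=\prod_{\sigma\in G}\sigma\bigl(\theta_1\cdots\theta_r\,\omega^k\bigr).
\]
This is a nonzero $G$-invariant form of weight $\ell$. It has the following property, in which the variables are indexed by the pairs $(\sigma,a)$ and $(\sigma,i)$.
\begin{quote}
$(*)$\quad If $Q$ is a polynomial over $\Q$ of degree at most $R$ in each $\sigma a$, and at most $2g+1$ in each $\sigma y_i$, then $Q\Omega$ is good.
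\end{quote}
Indeed, we may assume that $Q$ is a monomial, and treat each factor of $\Omega$ separately. A power $a^j$ with $j\le R$ is absorbed by replacing $\theta_i$ with $a_i\theta_i$ for $j$ of the indices with $a_i=a$. A power $y_i^j$ with $j\le2g+1$ carries $\Lambda_i^2$ into $\Lambda_i^k$. So $(*)$ follows from \eqref{e:good} and \eqref{e:key}.

Let $\Xi_i$ be the product of the nonzero differences $\sigma y_i-\sigma'y_i$, over ordered pairs $(\sigma,\sigma')\in G^2$, and let $\Xi=\Xi_1\cdots\Xi_r$. Then $\Xi$ is nonzero and $G$-invariant, and it has degree at most $2g$ in each $\sigma y_i$.

Let $H\subset F$ be the set of nonzero coefficients of the polynomials $\prod_\sigma(U-\sigma a)$, $a\in S$, and $\prod_\sigma(U-\sigma y_i)$, $1\le i\le r$. Then $1\in H$, and $L$ is algebraic over $\Q(H)$. The forms
\[
\Omega_h=h\,P^{g\ell}\,\Xi\,\Omega\qquad(h\in H)
\]
are $G$-invariant, so they are forms of $F$. Their ratios generate $\Q(H)$. Each $h$ has degree at most $1$ in each variable, and $tP=P_t$. So $(*)$ shows that
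\begin{equation}\label{e:three}
\Omega_h,\qquad \Omega_h/\Xi,\qquad t^{g\ell}\,\Omega_h\quad(t\in T)\qquad\text{are all good.}
\end{equation}
In particular $A_w(\Omega_h)\ge0$ for every valuation $w$ of $F$, by (F2).

\subsubsection{Regularity}
Let $w$ be admissible for $(T',Y')$, and let $w'$ extend it to $L$, with ramification index $e\le g$. By (F2) we must show that $A_{w'}(\Omega_h)\ge e\ell$.

If $w'(t)\le-1$ for some $t\in T$, then $A_{w'}(t^{g\ell}\Omega_h)\ge0$ gives $A_{w'}(\Omega_h)\ge g\ell$, as required.

Otherwise all elements of $T$ and $Y$ are integral at $w'$. As $Y$ is closed under inversion, its elements are units. If $e=1$, then $A_{w'}(\Omega_h)\ge\ell$ by (F1).

If $e>1$, some $\sigma\in G$ acts on $L$ as a nontrivial element of the inertia group. Then $w'(\sigma z-z)>0$ for every integral $z$. If $\sigma$ acted nontrivially on $L_0$, there would be $b\in T$ with $1/(\sigma b-b)\in T$, which is impossible because $T$ is integral. So $\sigma$ moves a conjugate of some $x_j$. Since all the $x_i$ have the same stabilizer, $\sigma$ moves a conjugate of $y_i$ for every $i$. These conjugates are units, so $w'(\Xi_i)\ge1$ for every $i$. By \eqref{e:three},
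\[
A_{w'}(\Omega_h)\ge w'(\Xi)\ge r\ge g\ell .
\]

Thus the $\Omega_h$ are regular at all admissible valuations, and $F$ is algebraic over their ratios. This contradicts Lemma \ref{l:LV}, and completes the proofs of Proposition \ref{p:siegel} and Theorem \ref{t:main}. \qed

\section{Quadratic rational functions}\label{s:quad}

\subsection{A critical 2-cycle}
Conjecture \ref{c:two} is decided at the real place. For the real dynamics of quadratic rational functions in general, see \cite[\S10]{Mil1}.

\begin{proof}[Proof of Theorem \ref{t:two}]
Move the critical point to $\infty$ and its image to $0$. Then $\phi(z)=1/(Az^2+Bz)$ with $A\ne0$. Let $O$ be a real cycle other than $\{0,\infty\}$. Recall that a cycle contained in an interval of monotonicity has length at most $2$. If $B=0$, then $O$ lies in the half-line $\{Az>0\}$, and we are done. Otherwise a real scaling gives
\[
\phi(z)=\frac a{z(z+2)},\qquad a\neq0 .
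\]
This function is monotone on each of $(-\infty,-2)$, $(-2,-1]$, $[-1,0)$ and $(0,\infty)$.

Let $a>0$. The interval $(0,\infty)$ is invariant and contains $\phi((-\infty,-2))$. So we may assume that $O\subset(-2,0)$, and then $O\subset\phi((-2,0))=(-\infty,-a]$. If $O$ meets $[-1,0)$, then $a\le1$ and $O$ meets $[-1,-a]$. This interval is invariant, since its image is $[-1/(2-a),-a]$. Hence $O$ lies in $[-1,-a]$ or in $(-2,-1)$, and $\#O\le2$.

Let $a<0$. The positive values of $\phi$ are taken exactly on $(-2,0)$, and they are at least $|a|$. So a positive point of $O$ is mapped into $[-1/(|a|+2),0)\subset[-1,0)$. If $O$ meets $(-2,\infty)$, it therefore alternates between $[-1,0)$ and $(0,\infty)$. Since $\phi$ increases on both intervals, $\phi^2$ is an increasing permutation of the finite set $O\cap(0,\infty)$, and $\#O=2$. Otherwise $O\subset(-\infty,-2)$, and again $\#O\le2$.
\end{proof}

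\subsection{A critical 3-cycle}
Moving the critical cycle to $0\mapsto\infty\mapsto1$, with $0$ critical, gives the family
\[
\phi_c(z)=\frac{(z-1)(z+c)}{z^2},\qquad \phi_c'(z)=\frac{2c-(c-1)z}{z^3},\qquad c\ne0 .
\]
The parameter $a$ of \cite{Vis} is given by $c=1/(a+1)$. Fix $m\ge5$. Take an irreducible component over $\C$ of the curve $\phi_c^m(z)=z$ on which $z$ generically has period exactly $m$, and let $W$ be its smooth projective model. Consider the functions
\[
z_i=\phi_c^i(z),\qquad \lambda=\prod_{i=0}^{m-1}\phi_c'(z_i)
\]
on $W$, and let $\delta$ be the degree of $c:W\to\PP^1$. A \emph{cusp} is a point where $c=0$ or $c=\infty$. We show that $\lambda$ has large degree, and that $c$ ramifies wherever $\lambda=1$.

We use Fatou's theorem that every attracting cycle attracts a critical point, and that every cycle whose multiplier is a root of unity attracts a critical point with infinite orbit \cite{Mil2}.

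\subsubsection{The multiplier at the cusps}

\begin{lemma}\label{l:cusp}
We have $\deg\lambda\ge m\delta$, and $\lambda\ne1$ at every cusp.
\end{lemma}

\begin{proof}
The functions $z_i$ have zeros and poles only at cusps. Otherwise nearby points of $W$ would give $m$-cycles in the basin of the critical cycle. Put $\mu_i=z_i^2\phi_c'(z_i)=1-c+2c/z_i$. Below, bars denote values at a cusp.

At a cusp with $c=0$ we have $\ord\mu_i\le0$ unless $\overline{z_i/c}=-2$. If $\zeta=\overline{z_i/c}\notin\{0,-1,\infty\}$, a direct computation gives $\overline{z_{i+3}/c}=\zeta^2/(\zeta+1)$. Starting from $\zeta=-2$, this recursion produces a strictly decreasing real sequence, which contradicts periodicity. So $\ord\mu_i\le0$.

At a cusp with $c=\infty$ we have $\ord\mu_i\le\ord c$ unless $\bar z_i=2$. If $\zeta=\bar z_i\notin\{0,1,\infty\}$, then $\bar z_{i+2}=1+\zeta^2/(\zeta-1)$. Starting from $\zeta=2$, this produces a strictly increasing sequence. So $\ord\mu_i\le\ord c$.

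The orders of $z_i$ at the cusps sum to zero. Hence the orders of $\lambda=\prod\mu_i z_i^{-2}$ at the cusps sum to at most $-m\delta$, and $\deg\lambda\ge m\delta$.

Suppose $\lambda=1$ at a cusp. As $\lambda$ is nonconstant, there is an arc ending at the cusp along which $|\lambda|<1$ and $z$ has period $m$. The corresponding maps lie in one hyperbolic component, with attracting cycles of lengths $3$ and $m$. By Epstein's theorem \cite{Eps2}, a hyperbolic component of quadratic rational maps with two attracting cycles, neither of them a fixed point, has compact closure in moduli space. So for some sequence $c_j\to0$ or $\infty$, suitable conjugates of $\phi_{c_j}$ converge to a quadratic map $\psi$.

Along a subsequence, the critical $3$-cycles converge to a critical cycle of $\psi$. They cannot collapse, because a critical fixed point of $\psi$ is a simple root of $\psi^3(z)=z$. So the M\"obius maps carrying these cycles to $0,\infty,1$ converge, and $\phi_{c_j}$ converges to a quadratic map. This contradicts $c_j\to0$ or $\infty$.
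\end{proof}

\subsubsection{Transversality}
The next lemma is proved by the method of quadratic differentials of Epstein \cite{Eps1} and Levin \cite{Lev}; compare \cite{BT}.

\begin{lemma}\label{l:trans}
Let $w_0,\dots,w_{p-1}$ be a cycle of $f=\phi_{c_0}$ whose multiplier $\rho$ is a root of unity.
\begin{enumerate}[(i)]
\item If $\rho=1$, then $\partial_c\phi_c^p(w_0)\ne0$ at $c_0$.
\item If $\rho\ne1$, the multiplier $\rho(c)$ of the continued cycle satisfies $\rho'(c_0)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second critical point $\kappa=2c_0/(c_0-1)$ has infinite orbit. In particular $\kappa\ne0,1,\infty$. To first order, $\phi_{c_0+\epsilon}=f\circ(\mathrm{id}+\epsilon\chi)$, where
\[
\chi=\frac{z(z-1)}{2c_0-(c_0-1)z}\,\frac{\partial}{\partial z}.
\]
This vector field vanishes at $0,1,\infty$. Its only pole is a simple pole at $\kappa$.

We choose polar parts of a quadratic differential along the cycle that are invariant under $f$. In case (i) take $r_i\,dz^2/(z-w_i)$, where $r_p=1$ and $r_i=f'(w_i)r_{i+1}$, so that $r_0=1$. In case (ii) choose local coordinates $u_i$ at $w_i$ with $u_{i+1}\circ f=u_i$ for $i<p-1$ and $u_0\circ f=\rho u_{p-1}+O(u_{p-1}^3)$, and take the polar parts of $(du_i/u_i)^2$. There is a meromorphic quadratic differential $q$ with these polar parts, with at most simple poles at $0,1,\infty$, and with no other poles.

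The $1$-form $\chi q$ has poles only on the cycle and at $\kappa$. In case (i) its residues on the cycle sum to
\[
\sum_i r_{i+1}\,\partial_c\phi_c(w_i)=\partial_c\phi_c^p(w_0).
\]
In case (ii), write $\chi=\chi_i(u_i)\,\partial/\partial u_i$. The residues sum to $\sum\chi_i'(0)$. This equals $\rho'(c_0)/\rho$, because $f$ has no quadratic terms in these coordinates. If the lemma fails, the residue theorem therefore shows that $q$ vanishes at $\kappa$.

Then $f_*q$ is holomorphic at $f(\kappa)$, and it has the same polar parts as $q$ along the cycle. So $q-f_*q$ has at most three poles, all simple, and hence $f_*q=q$.

Let $U=\emptyset$ in case (i), and $U=\bigcup_i\{|u_i|<\epsilon\}$ in case (ii). Since $|\rho|=1$,
\[
\int_{\PP^1\setminus U}\bigl(f_*|q|-|f_*q|\bigr)=\int_{\PP^1\setminus f^{-1}(U)}|q|-\int_{\PP^1\setminus U}|q|\le\int_{U\setminus f^{-1}(U)}|q|=O(\epsilon^2).
\]
The integrand on the left is nonnegative, so it vanishes. Let $\iota$ be the nontrivial involution with $f\circ\iota=f$. We obtain $|q+\iota^*q|=|q|+|\iota^*q|$. The meromorphic function $\iota^*q/q$ is therefore real-valued, and so it is a nonzero constant. But $q$ has a pole at $w_0$ and none at the non-periodic point $\iota(w_0)$. This is a contradiction.
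\end{proof}

\subsubsection{The genus and the six graphs}

\begin{proof}[Proof of Theorem \ref{t:three}]
Let $P\in W$ satisfy $\lambda(P)=1$. By Lemma \ref{l:cusp}, $P$ is not a cusp. We claim that
\begin{equation}\label{e:ram}
\ord_P(dc)\ge\tfrac12\ord_P(\lambda-1).
\end{equation}
Let $z(P)$ have period $p\mid m$ and multiplier $\rho$, so that $\rho^{m/p}=1$. Put $\Phi(c,z)=\phi_c^m(z)-z$.

If $\rho=1$, then $\partial_c\Phi=\frac mp\,\partial_c\phi_c^p\ne0$ at $P$, by Lemma \ref{l:trans}(i). The relation $(\lambda-1)\,dz+\partial_c\Phi\,dc=0$ on $W$ gives \eqref{e:ram}.

If $\rho\ne1$, then $p<m$, and $z(P)$ continues to a holomorphic point $w(c)$ of period $p$. Put $u=z-w(c)$ and write $\Phi=u\Psi(c,u)$. Then $\Psi(c,0)=\rho(c)^{m/p}-1$, so $\partial_c\Psi\ne0$ at $P$ by Lemma \ref{l:trans}(ii). Near $P$, the curve $W$ is thus the smooth curve $\Psi=0$, with local parameter $u$. On it we have
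\[
\lambda-1=u\,\partial_u\Psi,\qquad \partial_c\Psi\,dc=-\partial_u\Psi\,du .
\]
Hence $\ord_P(\lambda-1)=1+\ord_P(dc)$. Also $\ord_P(dc)\ge1$, because $z$ and $\phi_c^p(z)$ give two distinct nearby points of $\Psi=0$ with the same $c$. This proves \eqref{e:ram}.

By the Riemann--Hurwitz formula and Lemma \ref{l:cusp},
\[
2\,\mathrm{genus}(W)-2\ \ge\ -2\delta+\tfrac12\deg\lambda\ \ge\ \tfrac12(m-4)\,\delta\ >\ 0 .
\]
The finiteness statement now follows from Faltings' theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:six}]
By Theorem \ref{t:main}, the periods of the rational periodic points of $\phi_c$, for $c\in\Q^*$, are bounded independently of $c$. By Theorem \ref{t:three}, only finitely many $c$ give a rational cycle of length at least $5$. A second rational $3$-cycle and a rational $4$-cycle are excluded in \cite[\S4.3]{Vis}. So the conclusion of Conjecture \ref{c:three} holds for all but finitely many $c$.

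The proof of \cite[Proposition 1]{Vis} applies to each such map separately. It shows that the map either has one of the six listed graphs or admits one of nine further graphs. Eight of these are excluded unconditionally in \cite[\S4.2]{Vis}. The ninth, N3H2, is parametrized by a curve of genus $6$. By Faltings' theorem it occurs for only finitely many $c$.
\end{proof}

\end{document}
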